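# Irreducible Characters of Generalized Quantum Groups and Supergroups in Large Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Kazhdan–Lusztig-type formula for the characters of all irreducible highest weight modules of the generalized quantum groups with finite root systems. It holds over every field whose characteristic is zero or exceeds a bound depending only on the rank. The same proof gives the analogue of Lusztig's conjecture, in large characteristic, for the algebraic supergroups of all the types $A$–$G$.

## 1 Introduction

In 1980, G. Lusztig [L1] conjectured a character formula for the irreducible modules of a reductive group in characteristic $p$. For large $p$, H. H. Andersen, J. C. Jantzen and W. Soergel [AJS] deduced it from its counterpart for quantum groups at a $p$-th root of unity. G. Williamson [Wi] showed that $p$ has to be very large. For generalized quantum groups in characteristic zero, H. Yamane [Ya] found the characters of the typical finite-dimensional irreducible modules. Here we treat all highest weights, and we prove the analogue of the Andersen–Jantzen–Soergel theorem for generalized quantum groups and for algebraic supergroups.

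Let $\mathbb K$ be a field, $I=\{1,\dots,\theta\}$ and $\mathfrak A=\bigoplus_{i\in I}\mathbb Z\alpha_i$. Let $\chi:\mathfrak A\times\mathfrak A\to\mathbb K^\times$ be a bicharacter. The generalized quantum group $U=U^-U^0U^+$ is an $\mathfrak A$-graded algebra with generators $E_i,F_i$ $(i\in I)$ and $K_\alpha,L_\alpha$ $(\alpha\in\mathfrak A)$. Its subalgebras $U^\pm$ are Nichols algebras of diagonal type. Writing $K_i=K_{\alpha_i}$ and $L_i=L_{\alpha_i}$, we have
$$[E_i,F_j]=\delta_{ij}(L_i-K_i),\quad K_\alpha XK_\alpha^{-1}=\chi(\alpha,\mu)X,\quad L_\alpha XL_\alpha^{-1}=\chi(\mu,\alpha)^{-1}X\quad(X\in U_\mu).$$
Let $R_+$ be Kharchenko's set of positive roots. Put $q_{ij}=\chi(\alpha_i,\alpha_j)$ and $q_\beta=\chi(\beta,\beta)$, and let $c_\beta\le\infty$ be the order of $q_\beta$. We assume throughout that
$$N:=|R_+|<\infty,\qquad q_\beta\ne1\quad(\beta\in R_+).\tag{1.1}$$
In characteristic zero the second condition only excludes isolated vertices of Heisenberg type. The character of $U^-$ is
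$$H=\prod_{\beta\in R_+}\ \sum_{0\le m<c_\beta}e^{-m\beta}.$$

Let $\Lambda:U^0\to\mathbb K$ be an algebra homomorphism. Let $L(\Lambda)$ be the irreducible module of highest weight $\Lambda$, graded with its highest vector in degree $0$. Define the homomorphism $\hat\rho:\mathfrak A\to\mathbb K^\times$ by $\hat\rho(\alpha_i)=q_{ii}$, and put
$$z_\beta(\mu)=\hat\rho(\beta)\,\chi(\beta,\mu)\chi(\mu,\beta)\,\Lambda(K_\beta L_{-\beta})\qquad(\beta,\mu\in\mathfrak A).$$
We call $\beta\in R_+$ *active at* $\mu$ if $z_\beta(\mu)\in q_\beta^{\mathbb Z}\setminus\{1\}$. Let $a(\mu)$ be the number of roots active at $\mu$. If $z_\beta(\mu)=q_\beta^n\neq1$ for some $n>0$, take the least such $n$ and put $\beta{\downarrow}\mu=\mu-n\beta$.

Define a continuous $\mathbb Z[v^{\pm1}]$-linear operator $T_\beta$ on $\mathbb Z[v^{\pm1}][[e^{-\alpha_i}\,|\,i\in I]]$ as follows. If $\beta$ is not active at $\mu$, then $T_\beta e^\mu=e^\mu$. Otherwise
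$$T_\beta e^\mu=ve^\mu+(1-v^2)\sum_{k\ge1}(-v)^{k-1}e^{(\beta\downarrow)^k\mu},$$
where undefined terms are omitted. Number the positive roots $\beta_1,\dots,\beta_N$ by a reduced expression of the longest element of the Weyl groupoid, and put
$$\Psi\Big(\sum_\mu f_\mu(v)e^\mu\Big)=\sum_\mu f_\mu(v^{-1})\,v^{-a(\mu)}\,T_{\beta_1}\cdots T_{\beta_N}e^\mu .$$

**Theorem 1.1.** *For every $\theta$ there exists $p_0(\theta)$ with the following property. Let $\mathbb K$ have characteristic $0$ or at least $p_0(\theta)$, let $\chi$ satisfy (1.1), and let $\Lambda$ be arbitrary. Then there is a unique $P_\Lambda\in1+v\mathbb Z[v][[e^{-\alpha_i}\,|\,i\in I]]$ with $\Psi(P_\Lambda)=P_\Lambda$, and*
$$\operatorname{ch}L(\Lambda)=P_\Lambda|_{v=1}\cdot H .$$

The equation $\Psi(P_\Lambda)=P_\Lambda$ determines the coefficients of $P_\Lambda$ one after another. The main point is that $p_0$ does not depend on $\chi$, on the orders $c_\beta$, on $\Lambda$, or on the weight space.

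Now let $\mathfrak g$ be a simple Lie algebra or one of $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$, $F(4)$, $G(3)$, $D(2,1;a)$ with $a\in\mathbb Q\setminus\{0,-1\}$. Fix any system of simple roots and an invariant form $(\,,)$ that is integral on the root lattice $\mathfrak A$. Write $|\alpha|$ for the parity of $\alpha$.

Let $G$ be the corresponding supergroup over an algebraically closed field of characteristic $p$, chosen so that the derived group of its even part $G_0$ is simply connected. For a character $\lambda$ of the maximal torus, let $\widehat L(\lambda)$ be the graded irreducible restricted $\operatorname{Lie}(G)$-module of highest weight $\lambda$. Take a primitive $p$-th root of unity $\zeta\in\mathbb C$ and, reading exponents modulo $p$, put
$$\chi(\alpha,\beta)=(-1)^{|\alpha||\beta|}\zeta^{(\alpha,\beta)},\qquad\Lambda(K_\alpha)=\zeta^{2(\lambda,\alpha)},\qquad\Lambda(L_\alpha)=1.\tag{1.2}$$

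**Theorem 1.2.** *There exists $p_0(\mathfrak g)$ such that the following hold for all $p\ge p_0(\mathfrak g)$.*

(1) *For every $\lambda$, we have $\operatorname{ch}\widehat L(\lambda)=e^\lambda\operatorname{ch}L(\Lambda)=e^\lambda P_\Lambda|_{v=1}\,H$.*

(2) *The characters of the irreducible $G$-modules are the products $\operatorname{ch}\widehat L(\lambda)\cdot\operatorname{ch}L_0^{[1]}$, where $\operatorname{ch}\widehat L(\lambda)$ is invariant under the Weyl group of $G_0$, and $L_0^{[1]}$ is the Frobenius twist of an irreducible $G_0$-module.*

Since the theorem also applies to the simple factors of $G_0$, it determines all irreducible characters of $G$. Our bounds $p_0$ are not effective.

For Lie superalgebras in characteristic zero, see [Se], [Br], [CLW] and [BW]. For $\dim U^+<\infty$ in characteristic zero, C. Vay [Va] proved the linkage principle and the character formula for $1$-atypical modules. He also suggested a relation with the modular Lie superalgebras of [PS], and Theorem 1.2 establishes such a relation. Typical modular blocks were studied in [Zh], and tensor product theorems were proved in [Ku], [SW] and [Sh]. A geometric approach to Kazhdan–Lusztig theory for certain quantum supergroups at roots of unity is developed in [TY]. Divided power forms are constructed in [AV] and [FTWY].

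The proof has two parts. In Section 3 we obtain the formula at complex roots of unity. We use the description of quantum groups by local systems on configuration spaces [SV], [BFS], [KaS], and the identification of Jantzen filtrations with weight filtrations [BB]. That Jantzen filtrations determine characters is an idea of Gabber and Joseph [GJ]. Products similar to $\Psi$ occur in [L2] and [Dy].

In Sections 4 and 5 we pass to characteristic $p$. The deformation and its localization in codimension one come from [AJS]. We replace their combinatorial category by a rigidity theorem, which is proved with the contravariant duality in the manner of Gelfand's trick. It reduces the problem to rank two in characteristic zero.

## 2 Generalized quantum groups

### 2.1 Preliminaries

The elements $e_i=L_i^{-1}E_i$ satisfy
$$e_iF_j=q_{ji}^{-1}F_je_i+\delta_{ij}(1-K_iL_i^{-1}).\tag{2.1}$$
The dimension of a weight space of $L(\Lambda)$ is the rank of its *word matrix*. The entries of this matrix are the scalars by which the elements $e_{i_m}\cdots e_{i_1}F_{j_1}\cdots F_{j_m}$ act on the highest vector. They are Laurent polynomials over $\mathbb Z$ in the $q_{ij}$ and the $\Lambda(K_iL_i^{-1})$.

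Given a bicharacter $b$, multiply $F_j$ in degree $\mu$ by $b(\alpha_j,\mu)$, and multiply the opposite map $e_j$ by the inverse scalar. This multiplies the coefficient $q_{ji}^{-1}$ in (2.1) by $b(\alpha_i,\alpha_j)/b(\alpha_j,\alpha_i)$. So only $q_{ii}$, $q_{ij}q_{ji}$ and $\Lambda(K_iL_i^{-1})$ matter. After extending $\mathbb K$, we assume from now on that $\chi$ is symmetric.

For $j\ne i$, let $N_{ij}$ be the least $m\ge0$ with $q_{ii}^{m+1}=1$ or $q_{ii}^mq_{ij}^2=1$. The reflection at $i$ replaces the base $(\alpha_j)$ by the base formed by $-\alpha_i$ and the $\alpha_j+N_{ij}\alpha_i$. We use the following facts from [H1], [H3], [HY]; see also [Ya, Section 2].

* A reflection changes the set of positive roots only by replacing $\alpha_i$ with $-\alpha_i$. The bases obtained by iterated reflections correspond to the chambers of the root arrangement.
* Conversely, if all iterated reflections are defined and give finitely many bases, then the roots are the members of these bases. Thus $R_+$ is determined by finitely many multiplicative equalities and inequalities among the $q_{ij}$.
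* The algebra of the reflected base is identified with $U$ by a Lusztig isomorphism. It preserves the grading, is the identity on $U^0$, and sends the $i$-th generators to $F_iL_i^{-1}$ and $K_i^{-1}E_i$.
* For $J\subset I$, let $U_J$ be generated by $U^0$ and the $E_j,F_j$ $(j\in J)$. Then $U^-$ is a free right $U_J^-$-module.

A *gallery* is a sequence of bases $\pi_0,\dots,\pi_N$, starting at the given one, whose $k$-th step is the reflection in a root $\beta_k\in R_+$. It can start with any simple root. The numbering of $R_+$ in the Introduction comes from a gallery.

Let $\xi_J:\mathfrak A\to\mathbb Z$ send $\alpha_j$ to $0$ for $j\in J$ and to $1$ otherwise. Let $Z$ be a $U_J$-module concentrated in one $\xi_J$-degree. Let $\operatorname{Ind}Z$ be the largest quotient of $U\otimes_{U_J}Z$ that vanishes in higher $\xi_J$-degrees. It equals $U^-\otimes_{U_J^-}Z$, so $\operatorname{Ind}$ is exact. For $J=\{i\}$, the reflection at $i$ changes neither $U_J$ nor $\xi_J$, and hence does not change $\operatorname{Ind}$.

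### 2.2 Deformed Verma modules

Until Subsection 5.3, $\mathbb K$ is algebraically closed of characteristic zero and all $c_\beta$ are finite. Put
$$S=\mathbb K[[t_i\,|\,i\in I]],\qquad t_{\sum m_i\alpha_i}=\sum m_it_i,\qquad\Delta=\prod_{\beta\in R_+}t_\beta,\qquad\mathbb F=\operatorname{Frac}S .$$
Fix a constant $\varpi\in\mathbb K^\times$, which will matter only in Subsection 5.4. We consider graded $U\otimes S$-modules on whose part of degree $\mu$ the element $K_\alpha L_{\alpha'}$ acts by
$$\exp(\varpi t_\alpha)\,\Lambda(K_\alpha L_{\alpha'})\,\chi(\alpha-\alpha',\mu).$$
They are the modules over the algebra $\dot U=\bigoplus_\mu U^-\otimes S1_\mu\otimes U^+$. This algebra has an anti-involution $\tau$ that fixes the $1_\mu$ and exchanges $F_i$ with $\varpi^{-1}E_i$.

Let $M(\mu)$ be the Verma module over $S$ with generator $v_\mu$ of degree $\mu$, and let $L(\mu)$ be its simple quotient. Thus $L(0)=L(\Lambda)$. Multiplicities $[M(\mu):L(\kappa)]$ refer to the fibre at $t=0$. The dual lattice of $M(\mu)$ for the contravariant form is
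$$M(\mu)^\#=\{m\in M(\mu)\otimes\mathbb F\mid(\dot Um)_\mu\subset Sv_\mu\}.$$

Fix a gallery. Let $M_k=M_k(\mu)$ be the Verma module for $\pi_k$ generated in degree $\mu-\sum_{j\le k}(c_{\beta_j}-1)\beta_j$. The reflection at $i$ multiplies $\hat\rho(\alpha)$ by $\chi(\alpha,\alpha_i)^{2(c_{\alpha_i}-1)}$ [Ya, Subsection 3.3]. Hence the numbers $z_\beta$, computed for $\pi_k$ at this degree, are again $z_\beta(\mu)$. The next lemma is a deformed version of arguments in [AJS] and [Va].

**Lemma 2.1.** *The form on $M(\mu)\otimes\mathbb F$ is non-degenerate, and there are inclusions*
$$M(\mu)=M_0\subset M_1\subset\dots\subset M_N=M(\mu)^\#.$$
*If $\beta=\beta_k$ is not active at $\mu$, then $M_{k-1}=M_k$. If it is active, then $t_\beta M_k\subset M_{k-1}$ and*
$$M_k(\mu)/M_{k-1}(\mu)\cong M_{k-1}(\beta{\downarrow}\mu)/t_\beta M_k(\beta{\downarrow}\mu).$$
*The dual lattice of $M_N$, as a Verma module for $\pi_N$, is $\big(\prod_{\beta\ \mathrm{active}}t_\beta^{-1}\big)M_0$.*

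*Proof.* Consider first rank one, with root $\beta$. For $0<j<c_\beta$, the vector $EF^jv_\mu$ is a unit multiple of
$$\big(1-q_\beta^{-j}z_\beta(\mu)\exp(\varpi t_\beta)\big)F^{j-1}v_\mu .$$
If $\beta$ is not active, then $M^\#=M$. If $\beta{\downarrow}\mu=\mu-n\beta$, then $M^\#$ has the basis $F^jv_\mu$ $(j<n)$, $t_\beta^{-1}F^jv_\mu$ $(j\ge n)$. In both cases $M^\#$ is the Verma module for the opposite base, and all assertions follow.

Applying $\operatorname{Ind}$ gives the inclusions $M_{k-1}\subset M_k$ and their quotients. All $M_k$ have the same character. The quotient $M_k/M_{k-1}$ lives in degrees $\le\beta_k{\downarrow}\mu$, so all $M_k$ agree in degree $\mu$.

A nonzero left ideal of a finite-dimensional Nichols algebra contains its top component. So every nonzero graded submodule of $M_N|_{t=0}$ contains the part of degree $\mu$. The canonical map from $M_N$ to the contravariant dual of $M_0$ is therefore injective at $t=0$, and hence bijective. This proves non-degeneracy and $M_N=M_0^\#$. The last assertion follows by applying this to the reversed gallery. $\square$

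## 3 Jantzen filtrations at roots of unity

In this section $\mathbb K=\mathbb C$, $\varpi=1$, and $\chi$ and $\Lambda$ take their values in the roots of unity.

### 3.1 Elementary divisors

For a square matrix $B$ with nonzero determinant over a discrete valuation ring, put $\mathsf J(B)=\sum v^m$, where $m$ runs over the exponents of the elementary divisors. For $B$ over $S$ we use three versions of this invariant.

The first, $\mathsf J(B)$, is taken for the valuation given by the order of a power series. The second, $\mathsf J_\xi(B)$, is taken after substituting $t_i=\xi_it$. The exponents are determined by the orders of minors, so $\mathsf J_\xi(B)=\mathsf J(B)$ for $\xi$ outside a proper Zariski closed set.

For the third, fix $i$ and substitute $t_i=s$ and $t_j=t$ $(j\ne i)$. Regard $B$ as a map $X\to Y$ of free $\mathbb C[[s,t]]$-modules. Over $\mathbb C((t))[[s]]$, the images of the $B^{-1}(s^aY)$ modulo $s$ form the Jantzen filtration of the source. The images of the $Y\cap s^{-a}BX$ modulo $s$ filter the target, and $s^{-a}B$ identifies the $a$-th layers. Intersecting the filtrations with $X/sX$ and $Y/sY$ gives $\mathbb C[[t]]$-lattices in the layers. Let $B_a$ be the matrix of $s^{-a}B$ for these lattices, and put
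$$\mathsf J^{(i)}(B)=\sum_av^a\,\mathsf J(B_a).$$
All three invariants are additive for direct sums and unchanged by equivalence of matrices.

**Lemma 3.1.** *Let $\varphi:X\to Y$ be a morphism of flat formal families over $\mathbb C[[s]]$ in a $\mathbb C$-linear abelian category. Assume that it is invertible after inverting $s$, and let $Z_a$ be its Jantzen layers. Let $\mathcal I,\mathcal I'$ be exact functors to finite free $\mathbb C[[t]]$-modules, and let $\eta:\mathcal I\to\mathcal I'$ be invertible after inverting $t$. Then*
$$\mathsf J^{(i)}(\eta_Y\circ\mathcal I\varphi)=\sum_av^a\,\mathsf J(\eta_{Z_a}).$$

*Proof.* We have $\eta_Y\circ\mathcal I\varphi=\mathcal I'\varphi\circ\eta_X$, and $\eta_X,\eta_Y$ are invertible over $\mathbb C((t))[[s]]$. So the filtrations of the source and the target are obtained from those of $\varphi$ by applying $\mathcal I$ and $\mathcal I'$. Their steps are saturated, since the functors are exact with free values. The map of the $a$-th layers is $\eta_{Z_a}$. $\square$

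### 3.2 Configuration spaces

Fix $\mu$, and let $B_\nu$ be the Gram matrix of $M(\mu)$ in degree $\mu-\nu$. Add an index $0$ to $I$. Put $p_{ij}=q_{ij}^{-1}$, and let $p_{0i}=p_{i0}\in S$ be a square root of the eigenvalue of $K_iL_i^{-1}$ on $v_\mu$. On the free algebra on $x_0$ and the $x_i$, consider the symmetric form
$$(x_{i_1}\cdots x_{i_n},\,x_{j_1}\cdots x_{j_n})=\sum_{\sigma:\ j_{\sigma(a)}=i_a}\ \prod_{a<b,\ \sigma(a)>\sigma(b)}p_{i_ai_b}.\tag{3.1}$$
We use only words with at most one $x_0$. On the words without $x_0$, the rank of the form in degree $\nu$ is $\dim U^-_{-\nu}$.

**Lemma 3.2.** *Modulo its radical, the form (3.1) in degree $\alpha_0+\nu$ is equivalent to $\bigoplus_{\nu'+\nu''=\nu}B_{\nu'}^{\oplus\dim U^-_{-\nu''}}$.*

*Proof.* Let $\partial_i$ and $\partial_i'$ be the skew derivations adjoint to left and right multiplication by $x_i$. Extend $p$ to a bicharacter. For words $w$ in $I$, define
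$$m_\emptyset=x_0,\qquad m_{jw}=\operatorname{ad}_jm_w:=x_jm_w-p(\alpha_j,\deg m_w)\,m_wx_j .$$
For $i\in I$, the Leibniz rule gives $\partial'_im_w=0$ and
$$\partial_i\operatorname{ad}_jm_w=p_{ij}\operatorname{ad}_j\partial_im_w+\delta_{ij}\big(1-p(\alpha_i,\deg m_w)^2\big)m_w .$$
This is the relation (2.1). Modulo words ending in a letter of $I$, we have $m_w\equiv x_wx_0$. Hence $\big((m_w,m_{w'})\big)$ is the word matrix of $M(\mu)$. The products $m_wx_u$, with $u$ a word in $I$, form a basis, and $\partial_i'm_w=0$ gives
$$(m_wx_u,m_{w'}x_{u'})=(m_w,m_{w'})(x_u,x_{u'}).\qquad\square$$

Stratify $\mathbb C^n=\mathbb R^n+\mathbf i\mathbb R^n$ by the complexification of a real central hyperplane arrangement. Let $h$ be the inclusion of the open stratum. For a complex $\mathcal F$ constructible for this stratification, put $\Phi(\mathcal F)=R\Gamma_{\mathbf i\mathbb R^n}(\mathbb C^n,\mathcal F)$. This is a hyperbolic stalk in the sense of [KaS].

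**Lemma 3.3.** *$\Phi$ is an exact functor from perverse sheaves to vector spaces. For a local system $\mathcal L$ on the open stratum we have, up to the orientation line of $\mathbb R^n$,*
$$\Phi(h_!\mathcal L[n])=\bigoplus_C\Gamma(C+\mathbf i\mathbb R^n,\mathcal L),\qquad\Phi(h_*\mathcal L[n])=\bigoplus_{C'}\Gamma(\mathbb R^n+\mathbf iC',\mathcal L),$$
*where $C,C'$ run over the chambers. The $(C,C')$-component of the natural map is continuation through $C+\mathbf iC'$.*

*Proof.* The strata are stable under separate positive dilations of the real and imaginary parts. By the contraction lemma for conic complexes [KS, Proposition 3.7.5], we have $R\mathrm{Re}_*\mathcal F=\mathcal F|_{\mathbb R^n}$, and the maps that enlarge supports,
$$\Phi(\mathcal F)\to R\Gamma_c(\mathbb R^n,R\mathrm{Re}_*\mathcal F)\to R\Gamma(\mathbb R^n,R\mathrm{Im}_!\mathcal F),$$
are isomorphisms. The middle term gives the first formula, and the definition of $\Phi$ gives the second.

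A section $f$ over $C+\mathbf i\mathbb R^n$ is represented by $f\cdot\mathrm{Re}^*\omega$, where $\omega$ is an $n$-form with compact support in $C$ and integral $1$. Its $C'$-component is its integral along the fibres of $\mathrm{Im}$ over $C'$. This is the stated continuation.

The two formulas hold on every flat, and both place the cohomology in degree $0$. The first gives right $t$-exactness of $\Phi$, and the second gives left $t$-exactness. $\square$

We use the following theorem of Gabber and Beilinson–Bernstein ([BB, Sections 4 and 5.1]; see [DV] for complex Hodge modules).

**(BB)** *Let $f$ be a regular function on a smooth variety, and let $j$ be the inclusion of $\{f\ne0\}$. Let $\mathcal P$ underlie a polarizable pure Hodge module of weight $w$ on $\{f\neq0\}$. Then the morphism $j_!(\mathcal Pf^s)\to j_*(\mathcal Pf^s)$ over $\mathbb C[[s]]$ is invertible after inverting $s$, and the $a$-th step of its Jantzen filtration is $W_{w-a}\,j_!\mathcal P$.*

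**Proposition 3.4.** *We have $\mathsf J(B_\nu)=\mathsf J_\xi(B_\nu)=\mathsf J^{(i)}(B_\nu)$ for all $\xi\in\mathbb Z_{>0}^I$ and $i\in I$.*

*Proof.* Take coordinates $u_0,\dots,u_{n-1}$, where $u_0$ has colour $0$ and $\nu_i$ of the others have colour $i$. Consider the arrangement $\{u_a=u_b\}$, with the action of $\mathfrak S=\prod_i\mathfrak S_{\nu_i}$. Write $p_{ij}=\exp(-\pi\mathbf i\,r_{ij})$, and let $r_{ab}$ be the exponent for the colours of $a$ and $b$. Let $\mathcal L$ be the local system spanned by the branches of $\prod_{a<b}(u_a-u_b)^{r_{ab}}$. Coefficients in $S$ are understood as limits over its Artinian quotients.

On the two kinds of tubes in Lemma 3.3, take the principal branches of
$$\prod_{u_a>u_b\text{ on }C}(u_a-u_b)^{r_{ab}},\qquad\prod_{u_a>u_b\text{ on }C'}\big((u_a-u_b)/\mathbf i\big)^{r_{ab}}.$$
On $C+\mathbf iC'$, their ratio is a fixed unit times the product of the $p_{ab}$ over the pairs ordered differently by $C$ and $C'$. The group $\mathfrak S$ permutes these sections freely and acts on the orientation line by the sign. Let $\Phi^\epsilon$ be the sign-isotypic part of $\Phi$. Then $\Phi^\epsilon(h_!\mathcal L[n]\to h_*\mathcal L[n])$ is a unit times the matrix (3.1).

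Let $j$ be the inclusion of the locus where all $u_a\ne u_0$ $(a\neq0)$. Let $\mathcal P$ be the intermediate extension of $\mathcal L|_{t=0}[n]$ to this locus. It is pure, say of weight $w$, because the monodromy is finite. We have $\mathcal L=\mathcal L|_{t=0}\otimes\mathcal E$, where $\mathcal E$ extends to this locus and has monodromy $\exp(-t_i)$ around $u_a=u_0$ for $a$ of colour $i$. So the matrix (3.1) factors as
$$\Phi^\epsilon(h_!\mathcal L[n])\twoheadrightarrow\Phi^\epsilon j_!(\mathcal P\otimes\mathcal E)\xrightarrow{\ B'_\nu\ }\Phi^\epsilon j_*(\mathcal P\otimes\mathcal E)\hookrightarrow\Phi^\epsilon(h_*\mathcal L[n]).$$
By exactness, these $S$-modules are free and the outer maps are split.

Apply (BB) to $f=\prod_{a\ne0}(u_a-u_0)^{\xi_{\mathrm{colour}(a)}}$. It shows that $\det B'_\nu\ne0$ and
$$\mathsf J_\xi(B'_\nu)=\sum_mv^m\dim\Phi^\epsilon(\operatorname{gr}^W_{w-m}j_!\mathcal P).\tag{3.2}$$

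Next let $f_1$ be the product of the $u_a-u_0$ of colour $i$, and $f_2$ the product of the others. Write $j=j_2j_1$, where $j_2$ is the inclusion of $\{f_2\ne0\}$. By (BB), the Jantzen layers $Z_a$ of $j_{1!}\mathcal P$ for $f_1$ are pure of weight $w-a$. By (BB) again, the $b$-th Jantzen layer of $j_{2!}Z_a$ for $f_2$ is pure of weight $w-a-b$. These filtrations are $\mathfrak S$-stable, and $\operatorname{gr}^W$ is exact. Apply Lemma 3.1 to the functors $\Phi^\epsilon j_{2!}(-\cdot f_2^t)$ and $\Phi^\epsilon j_{2*}(-\cdot f_2^t)$. It shows that $\mathsf J^{(i)}(B'_\nu)$ also equals (3.2).

Since (3.2) does not depend on $\xi$, it equals $\mathsf J(B'_\nu)$. Lemma 3.2 and induction on $\nu$ transfer these equalities to $B_\nu$. $\square$

### 3.3 The formula at roots of unity

Put $\operatorname{ch}_vM(\mu)=\sum_\nu\mathsf J(B_\nu)e^{\mu-\nu}$. Define $\operatorname{ch}_vM_k(\mu)$ in the same way with the base $\pi_k$. By the Jantzen filtration along $\xi$,
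$$\operatorname{ch}_vM(\mu)\in\operatorname{ch}L(\mu)+\sum_{\kappa<\mu}v\mathbb Z_{\ge0}[v]\operatorname{ch}L(\kappa).\tag{3.3}$$
A bar denotes the substitution $v\mapsto v^{-1}$. Lemma 2.1 gives
$$\operatorname{ch}_vM_N(\mu)=v^{a(\mu)}\,\overline{\operatorname{ch}_vM(\mu)}.\tag{3.4}$$

**Theorem 3.5.** *The conclusion of Theorem 1.1 holds under the assumptions of this section.*

*Proof.* Let $\beta=\alpha_i$ and $J=\{i\}$. Let $Z(\kappa)$ be the simple $U_J$-module at $t=0$ with highest degree $\kappa$. Let $Z$ be a finite-dimensional graded $U_J$-module with composition factors $Z(\kappa)$, $\kappa\in\mu+\mathbb Z\beta$. Twist $Z[[t]]$ by multiplying $K_\alpha$ by $\exp(t\xi_J(\alpha))$. Let $\eta_Z$ be the canonical map from its induced module to its coinduced module, that is, to the contravariant dual of the module induced from the dual.

Apply Lemma 2.1 to a gallery starting with $\beta$. All $t_{\beta_k}$ with $k\ge2$ become invertible over $\mathbb C((t))$. So the module induced from $Z(\kappa)((t))$ is the image of a Verma module in its dual, and it is simple. By exactness, every $\eta_Z$ is invertible over $\mathbb C((t))$.

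Let $\mathsf p(\kappa)$ be the character whose coefficient in each degree is the invariant $\mathsf J$ of $\eta_{Z(\kappa)}$ in that degree. An element $\eta_Z(m)$ is divisible by $t^b$ exactly when the part of top $\xi_J$-degree of $Um$ is. Therefore $\mathsf p(\kappa)$ is unchanged by the reflection at $i$.

Let $\beta$ be active at $\mu$. The Jantzen layers of the rank one Verma module are $Z(\mu)$ and $Z(\beta{\downarrow}\mu)$. For the reflected base they come in the opposite order. Lemma 3.1 and Proposition 3.4 give
$$\operatorname{ch}_vM_0(\mu)=\mathsf p(\mu)+v\,\mathsf p(\beta{\downarrow}\mu),\qquad\operatorname{ch}_vM_1(\mu)=v\,\mathsf p(\mu)+\mathsf p(\beta{\downarrow}\mu).\tag{3.5}$$
If $\beta$ is not active, both characters equal $\mathsf p(\mu)$. The same holds at every step of a gallery.

Let $\mathsf M_k$ be the linear operator $e^\mu\mapsto\operatorname{ch}_vM_k(\mu)$. Eliminating $\mathsf p$ from (3.5) gives $\mathsf M_k=\mathsf M_{k-1}T_{\beta_k}$. Together with (3.4), this gives $\overline{\mathsf M_0f}=\mathsf M_0\Psi(f)$ for all $f$. So $P_\Lambda:=\mathsf M_0^{-1}\operatorname{ch}L(0)$ is fixed by $\Psi$, and it has the required form by (3.3). At $v=1$, the operator $\mathsf M_0$ is multiplication by $H$.

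Finally, a highest coefficient of the difference of two solutions is a bar-invariant element of $v\mathbb Z[v]$, hence zero. This proof of uniqueness works for all $\mathbb K$, $\chi$ and $\Lambda$. $\square$

**Lemma 3.6.** *If $a(\mu)\le2$, then $[M(\mu):L(\kappa)]\le1$ for all $\kappa$.*

*Proof.* The Verma modules attached to $\mu$ and the various bases have the same composition factors, and the head of each occurs once. Suppose that $L(\kappa)$ occurs and is none of these heads. By (3.3) and (3.4), we have $a(\mu)=2$, and the graded multiplicity is $mv$, with $m>0$, for every base. At an active root, (3.5) gives $f+vg=vf+g=mv$ with $f,g\in\mathbb Z_{\ge0}[v]$. This is impossible. $\square$

## 4 Rigidity

### 4.1 Admissible orders

In this section $S=k[[t_i\,|\,i\in I]]$, where $k$ is an integral domain containing $\mathbb Q$, not necessarily Noetherian. An *admissible order* consists of the following data:

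* a finite totally ordered set $\Sigma$, with an injective, partially defined map $\mu\mapsto\beta{\downarrow}\mu<\mu$ for each $\beta\in R_+$;
* finite free $S$-modules $C_\mu$ $(\mu\in\Sigma)$, called *cell modules*, with bases $(b_j)$ and symmetric forms $G_\mu$;
* a unital $S$-subalgebra $A\subset\prod_\mu\operatorname{End}C_\mu$.

At a prime of $S$, let $Y_\mu$ be the radical of $G_\mu$ on the fibre of $C_\mu$, and let $X_\mu$ be the quotient by it. We require three conditions.

(A1) $A$ has a basis $(c^\mu_{jl})$ such that $c^\mu_{jl}$ kills $C_\kappa$ for $\kappa<\mu$, acts on $C_\mu$ by $x\mapsto G_\mu(b_l,x)b_j$, and is adjoint to $c^\mu_{lj}$.

(A2) $\Delta G_\mu^{-1}$ has entries in $S$.

(A3) At the prime $(t_\beta)$, we have $Y_\mu\cong X_{\beta\downarrow\mu}$ as $A$-modules. The right side is $0$ if $\beta{\downarrow}\mu$ is undefined.

We write $\tau$ for the adjunction and put $A^-=\{a\in A\mid\tau a=-a\}$. The image of $A$ in $\prod_{\kappa\le\mu}\operatorname{End}C_\kappa$ is again admissible; we call it a *truncation* of $A$. If $k$ is a field and $e$ is a $\tau$-fixed idempotent, then $eAe$ is admissible with cell modules $eC_\mu$.

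Call a prime $\mathfrak p$ *subgeneric* if it contains at most one $t_\beta$. By (A1), the fibre of $A$ at $\mathfrak p$ is a cellular algebra. So the nonzero $X_\mu$ are absolutely simple and represent each simple module once [GL]. If $\mathfrak p$ contains no $t_\beta$, then $A_{\mathfrak p}=\prod_\mu(\operatorname{End}C_\mu)_{\mathfrak p}$.

Let $\mathfrak p$ be subgeneric and contain $t=t_\beta$. Choose a rational linear combination $\partial$ of the $\partial/\partial t_i$ with $\partial t=1$. The matrix $G'_\mu=tG_\mu^{-1}$ is regular at $\mathfrak p$, and
$$G'_\mu\,\partial G_\mu+(\partial G'_\mu)\,G_\mu=1 .$$
Hence $\Pi_\mu=G'_\mu\partial G_\mu$ reduces to a projection onto $Y_\mu$. In characteristic zero, traces determine composition factors. So (A3) is equivalent to
$$\operatorname{tr}(a\Pi_\mu)\equiv\operatorname{tr}\big(a(1-\Pi_{\beta\downarrow\mu})\big)\pmod t\qquad(a\in A).\tag{4.1}$$
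It follows that $Y_\mu\cong X_{\beta\downarrow\mu}$ also holds at $\mathfrak p$.

Split off a maximal unimodular summand of $(C_\mu)_{\mathfrak p}$, and apply the same identity to its orthogonal complement. This shows that the form on the complement is $t$ times a unimodular form.

**Lemma 4.1.** *Let $\mathfrak p$ be subgeneric and let $\mathcal N$ be any $S_{\mathfrak p}$-module. No nonzero element of $A^-\otimes\mathcal N$ commutes with $A$.*

*Proof.* It suffices to show that the commutator map $A^-\to\operatorname{Hom}(A,A)$ is split injective at $\mathfrak p$. So we may work in the fibre $\bar A$.

Lift orthogonal bases of the simple modules to a complete system of orthogonal $\tau$-fixed primitive idempotents $\varepsilon$. Each $\bar C_\mu$ has pairwise non-isomorphic composition factors, so $\dim\varepsilon\bar C_\mu\le1$. Thus $\tau$ acts trivially on the layers $\varepsilon\bar C_\mu\otimes\varepsilon\bar C_\mu$ of $\varepsilon\bar A\varepsilon$. Being an involution, it acts trivially on $\varepsilon\bar A\varepsilon$. A central element $z=\sum\varepsilon z\varepsilon$ is therefore $\tau$-fixed. $\square$

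**Lemma 4.2.** *Let $k$ be a field, and complete $S$ at a subgeneric prime containing $t=t_\beta$. Then $A$ consists of the families of endomorphisms that preserve all $C_\mu$ and $C_\mu^\#$ and commute with certain isomorphisms*
$$\phi_\mu:\ C_{\beta\downarrow\mu}/tC^\#_{\beta\downarrow\mu}\ \longrightarrow\ tC_\mu^\#/tC_\mu .$$
*In suitable bases, these are the families of block matrices*
$$\begin{pmatrix}a_\mu&t*\\ *&d_\mu\end{pmatrix}\qquad\text{with}\qquad d_\mu\equiv a_{\beta\downarrow\mu}\pmod t .$$
*The sizes of the blocks depend only on $\beta{\downarrow}$ and the ranks of the $C_\mu$.*

*Proof.* Choose orthogonal $\tau$-fixed primitive idempotents $\varepsilon_\mu$, one for each nonzero $X_\mu$, and put $\varepsilon=\sum\varepsilon_\mu$. Then $A\varepsilon A=A$, so it suffices to prove the first assertion for $\varepsilon A\varepsilon$.

The module $\varepsilon C_\mu$ has an orthogonal basis $x_\mu\in\varepsilon_\mu C_\mu$, $y_\mu\in\varepsilon_{\beta\downarrow\mu}C_\mu$, where a vector is omitted if its idempotent is absent. Their norms are a unit and $t$ times a unit. By (A1), $\varepsilon A\varepsilon$ is spanned by the $\varepsilon_\mu$ and the maps
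$$x_\mu\mapsto y_\mu,\qquad y_\mu\mapsto tx_\mu,\qquad y_\mu\mapsto ty_\mu,\tag{4.2}$$
each of which kills the other basis vectors. This is the asserted order. The block sizes are determined by $\operatorname{rank}C_\mu=\dim X_\mu+\dim X_{\beta\downarrow\mu}$. $\square$

### 4.2 Connections

Let $k$ be a field. A derivation $D$ of $k$ acts on $S$ through the coefficients, so $Dt_i=0$. We call $A$ *constant* if every such $D$ extends to a derivation of $A$. This property depends only on the $S$-algebra $A$.

Fix $D$. A *connection* is a family $\nabla=(D+\Gamma_\mu)$ of operators on the $C_\mu\otimes\mathbb F$ that preserve the forms:
$$DG_\mu=\Gamma_\mu^{T}G_\mu+G_\mu\Gamma_\mu.\tag{4.3}$$
Connections form a torsor under $A^-\otimes\mathbb F$. They correspond bijectively to the derivations of $A\otimes\mathbb F$ that extend $D$ and commute with $\tau$.

We call $\nabla$ *regular at* $\mathfrak p$ if $[\nabla,A_{\mathfrak p}]\subset A_{\mathfrak p}$. Averaging with $\tau$ shows that $D$ extends to $A_{\mathfrak p}$ exactly when some connection is regular at $\mathfrak p$. Since $A$ is free, regularity at all primes of height one implies regularity everywhere.

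**Lemma 4.3.** (1) *At a subgeneric prime $\mathfrak p$, regular connections exist, form a torsor under $A^-_{\mathfrak p}$, and preserve the lattices $(C_\mu)_{\mathfrak p}$.*

(2) *If all cell modules have rank one, then $A$ is constant.*

(3) *Let $e$ be a $\tau$-fixed idempotent. Then $A$ is constant if and only if $eAe$ and $(1-e)A(1-e)$ are.*

(4) *If $D$ extends to $A_{\mathfrak q}$ for every prime $\mathfrak q=(t_\beta,t_\gamma)$, then it extends to $A$.*

*Proof.* (1) Existence is the solvability of a linear system, so we may complete. In the bases of Lemma 4.2, the operator $D$ normalizes $A$ and preserves $C_\mu$ and $C_\mu^\#$. If $\mathfrak p$ contains no $t_\beta$, any bases have this property. The dual operator $G_\mu^{-1}\circ D\circ G_\mu$ has the same properties. The mean of the two is a regular connection that preserves the lattices. The torsor assertion is Lemma 4.1 for $\mathcal N=\mathbb F/S_{\mathfrak p}$.

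(2) There is only one connection, and (1) applies to it.

(3) If $\nabla$ is regular at $\mathfrak p$, so is $e\nabla e+(1-e)\nabla(1-e)$. This gives one implication. Together with the torsor assertion for the two corners, it shows that the direct sum of regular connections on the corners is regular at each prime of height one. This gives the other implication.

(4) Fix a connection $\nabla$. For each $\mathfrak p$ of height one, there is a unique class $x_{\mathfrak p}\in A^-\otimes\mathbb F/S_{\mathfrak p}$ such that $\nabla+x_{\mathfrak p}$ is regular at $\mathfrak p$. Almost all these classes are zero. Since $S$ is regular, its Cousin complex
$$\mathbb F\longrightarrow\bigoplus_{\operatorname{ht}\mathfrak p=1}\mathbb F/S_{\mathfrak p}\longrightarrow\bigoplus_{\operatorname{ht}\mathfrak q=2}H^2_{\mathfrak q}(S_{\mathfrak q})$$
is exact in the middle, and it stays so after tensoring with $A^-$. By (1) and the hypothesis, a regular connection exists at each $\mathfrak q$ of height two. So $(x_{\mathfrak p})$ is a cocycle, and it comes from a single $x\in A^-\otimes\mathbb F$. Then $\nabla+x$ is regular everywhere. $\square$

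The next lemma will be applied to tensor products.

**Lemma 4.4.** *Let $\iota:A\to A'$ be a unital homomorphism of admissible orders that commutes with $\tau$. Let $e\in A$ be a $\tau$-fixed idempotent, and put $e'=\iota(e)$. Assume the following.*

(a) *Each $C'_\mu$ has an $A$-stable filtration whose layers are pairwise different cell modules $C_\kappa$, called its constituents.*

(b) *Let $\kappa$ be a constituent of some $C'_\mu$ with $e'C'_\mu\ne0$, and let $\beta\in R_+$. Then either $X_\kappa$ and $Y_\kappa$ are both nonzero at $(t_\beta)$, or $\kappa$ lies in neither the domain nor the image of $\beta{\downarrow}$.*

*If $eAe$ is constant, then so is $e'A'e'$.*

*Proof.* By (a), $C'_\mu\otimes\mathbb F$ is an orthogonal sum of its constituents, with forms $n_\kappa G_\kappa$. So a connection $\nabla$ for $A$ induces a unique compatible connection $\nabla'$ for $A'$. On the constituent $\kappa$ it is $\nabla_\kappa+Dn_\kappa/2n_\kappa$. Likewise, an everywhere regular connection for $eAe$ induces a connection for $e'A'e'$. We show that the latter is regular at each prime $\mathfrak p$ of height one.

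Complete at $\mathfrak p$. As in Lemma 4.3 (3), extend the given connection to a connection $\nabla$ for $A$ that is regular at $\mathfrak p$ and commutes with $e$. If $\mathfrak p$ contains no $t_\beta$, then $C'_\mu$ is the direct sum of its constituents and the $n_\kappa$ are units. So $\nabla'$ preserves the lattices, which suffices.

Let $\mathfrak p=(t)$ with $t=t_\beta$, and consider only those $\mu$ with $e'C'_\mu\ne0$. By Lemma 4.2, it suffices to show that $\nabla'$ preserves the lattices $C'_\mu$, and that it commutes up to scalars with the maps $\phi'_\mu$ between them. Neither property changes when an element of $A^-$ is added to $\nabla$. So we may assume that $\nabla$ commutes with the idempotents $\varepsilon_\kappa$, and we may pass to $\varepsilon A\varepsilon$.

*The lattices.* Put $Z=\varepsilon C'_\mu$ and $Z_\kappa=\varepsilon_\kappa Z$. We have $tZ^\#\subset Z\subset Z^\#$. Define $\kappa^+$ by $\beta{\downarrow}\kappa^+=\kappa$. Then $Z_\kappa$ lies in the sum of at most two orthogonal lines $\mathbb Fx_\kappa$ and $\mathbb Fy_{\kappa^+}$. On a vector of norm $n$ in one of these lines, $\nabla'$ acts by $Dn/2n$. This is integral, because $Dt=0$. So $\nabla'$ preserves $Z_\kappa$ if $Z_\kappa$ splits along the lines.

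Otherwise $Z_\kappa$ is free of rank one over the ring $\varepsilon_\kappa A\varepsilon_\kappa=\{(a,b)\mid a\equiv b\bmod t\}$, and we say that $\kappa$ and $\kappa^+$ are *glued*. Let $n_1,n_2$ be the norms of the two components of a generator. Then $Z_\kappa=cZ_\kappa^\#$ with $c=(tn_1,-tn_2)$. Both $c$ and $t/c$ lie in the ring, so one of them is a unit. Hence $n_1/n_2\equiv-1$ and $Dn_1/n_1\equiv Dn_2/n_2$ modulo $t$. Again $\nabla'$ preserves $Z_\kappa$.

*The maps $\phi'_\mu$.* These are isomorphisms of absolutely simple $A'$-modules, so they are similitudes of the induced forms. Use $\phi'_\mu$ to compare the two connections induced by $\nabla'$. Their difference is an $A$-endomorphism of $tZ^\#/tZ$ that is the sum of a scalar and an antisymmetric map. It remains to show that every $A$-endomorphism of $tZ^\#/tZ$ is symmetric.

If $Z_\kappa$ does not split, its intersection with each line is $t$ times its projection. The first two maps in (4.2) send projections into intersections, and their composite is $t$. Therefore no constituent is glued to two others. For the same reason, the sublattice formed by a glued pair $\kappa,\kappa^+$ is generated by $Z_\kappa$. So it is the indecomposable projective module $Q_\kappa$ with head $X_\kappa$. Its dual lattice is generated by $Z_\kappa^\#$, and thus equals $Q_\kappa$ or $t^{-1}Q_\kappa$.

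Hence $Z$ is an orthogonal sum of cell modules and modules $Q_\kappa$. By (b), their nonzero contributions to $tZ^\#/tZ$ are of three kinds:

* $X_\kappa$, from an unglued constituent $\kappa^+$;
* $Q_\kappa/tQ_\kappa$, from a glued pair $\kappa,\kappa^+$; this module is self-dual, with head and socle $X_\kappa$;
* $X_\kappa$, from a constituent $\kappa$ that is isolated for $\beta{\downarrow}$.

A nonzero homomorphism between two different contributions would force them to share a constituent, contrary to (a). The endomorphisms of a single contribution are scalars or come from $\varepsilon_\kappa A\varepsilon_\kappa$, so they are symmetric. $\square$

### 4.3 Constant orders do not degenerate

**Proposition 4.5.** *Let $\mathcal O$ be a valuation ring containing $\mathbb Q$, with fraction field $k$. Let $A$ be an admissible order over $\mathcal O[[t_i]]$ whose extension to $k[[t_i]]$ is constant. If all entries of $G_\mu|_{t=0}$ lie in the maximal ideal of $\mathcal O$, then $G_\mu|_{t=0}=0$.*

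*Proof.* Let $d:k\to\Omega=\Omega_{k/\mathbb Q}$ be the universal derivation, and let $\Omega_0$ be the $\mathcal O$-span of $d\mathcal O$.

By Lemma 4.3 (1), for each derivation $D$ there are matrices $\Gamma_\mu$ over $k[[t_i]]$ that satisfy (4.3) and
$$Da+[\Gamma,a]\in A\otimes k[[t_i]]\qquad(a\in A).$$
These conditions form a linear system. The vector space $\Omega$ is a direct summand of $\prod_Dk$. So the system for $d$ has a solution $\Gamma$ with entries in $\Omega[[t_i]]$.

Let $\bar\Gamma$ be its image with entries in $\mathcal N=(\Omega/\Omega_0)[[t_i]]$. The entries of $dG_\mu$ and $da$ lie in $\Omega_0[[t_i]]$. Hence $\bar\Gamma\in A^-\otimes\mathcal N[1/\Delta]$ and $[\bar\Gamma,A]\subset A\otimes\mathcal N$. By Lemma 4.1, $\bar\Gamma$ lies in $A^-\otimes\mathcal N[t_\beta/\Delta]$ for each $\beta$. Any two of the $t_\beta$ are independent rational linear forms, so they form a regular sequence on $\mathcal N$. Therefore $\bigcap_\beta\mathcal N[t_\beta/\Delta]=\mathcal N$, and $\bar\Gamma\in A^-\otimes\mathcal N$.

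Subtract from $\Gamma$ a lift of $\bar\Gamma$ to $A^-\otimes\Omega[[t_i]]$. We obtain a solution of (4.3) with entries in $\Omega_0[[t_i]]$. Suppose that $G_\mu|_{t=0}\ne0$, and let $f$ be an entry of least valuation. Then (4.3) at $t=0$ gives
$$df/f=\sum_ja_j\,db_j\qquad(a_j,b_j\in\mathcal O).$$
Consider the normalization of $\mathbb Q[f,a_j,b_j]$, a subring of $\mathcal O$. Since the characteristic is zero, the equation holds among the differentials of its fraction field. The element $f$ is a nonzero non-unit of this ring, so it vanishes along a prime divisor. There $df/f$ has a pole, while the right side is regular. This is a contradiction. $\square$

## 5 Main result

### 5.1 Limits and boundedness

We return to Subsection 2.2, and fix a total order on $\mathfrak A$ that refines the dominance order. Let $e$ be a $\tau$-fixed idempotent matrix over $\dot U$. Then $e\dot Ue$ is admissible, and its cell modules are the nonzero $C_\mu=eM(\mu)$.

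Indeed, if $(y_jv_\mu)$, $y_j\in U^-\otimes S$, is a basis of $C_\mu$, then the elements $ey_j1_\mu\tau(y_l)e$ satisfy (A1) by the triangular decomposition. Conditions (A2) and (A3) follow from Lemma 2.1, because at $(t_{\beta_k})$ we have $M_{k-1}=M(\mu)$ and $M_k=M(\mu)^\#$.

Choose a $\tau$-fixed primitive idempotent $e_\kappa$ for $L(\kappa)$. Then $r_\mu:=\operatorname{rank}e_\kappa M(\mu)$ equals $[M(\mu):L(\kappa)]$. For $\mu\ne\kappa$, the matrix $G_\mu$ vanishes at the closed point. Its determinant is a unit times $\prod_\beta t_\beta^{m_\beta}$ with $m_\beta\le r_{\beta\downarrow\mu}$. Comparing orders gives
$$r_\mu\le\sum_\beta r_{\beta\downarrow\mu}\qquad(\mu\ne\kappa).\tag{5.1}$$
In particular, if $r_\mu\ne0$, then $\mu$ is joined to $\kappa$ by steps $\beta{\downarrow}$ within the support of $r$.

Now take a sequence $(\mathbb K_n,\chi_n,\Lambda_n)$ of rank $\theta$, where $\mathbb K_n\cong\mathbb C$ and all values of $\chi_n$ and $\Lambda_n$ are roots of unity. Fix a non-principal ultrafilter. All statements about $n$, including boundedness, are meant on a set belonging to it. By the classification [H2], we may assume that $R_+$ does not depend on $n$. Let $k$ be the ultraproduct of the $\mathbb K_n$.

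If $A_n$ are admissible orders and $\sum_\mu\operatorname{rank}C_\mu$ is bounded, we form their *limit* over $k[[t_i]]$, coefficient by coefficient. It is admissible, because (A1), (A2) and (4.1) are expressed by finitely many identities between matrices. Homomorphisms and filtrations with free layers pass to the limit in the same way.

The limit bicharacter $\chi$ has the root system $R_+$. As in [Ya], call a root *real* if $q_\beta\in k$ has infinite order, and *null* otherwise. The real roots form a root system in the usual sense, and $\chi(\beta,\mu)^2=q_\beta^{\langle\mu,\beta^\vee\rangle}$ for real $\beta$. Their Weyl group $W$ preserves the set of all roots and the values $q_\gamma$ [Ya, Subsections 2.3 and 3.1]. Regard $z(\mu)$ as a character of $\mathfrak A$. For a real root $\beta$ active at $\mu$, we have
$$z(\beta{\downarrow}\mu)=s_\beta\,z(\mu).\tag{5.2}$$

A finite-dimensional irreducible highest weight module $V$ for $\chi$ comes from modules with the same character for the $\chi_n$. Let $w_V(\alpha)$ be the eigenvalue of $K_\alpha L_{-\alpha}$ on its highest vector. Then $L(\kappa)\otimes V$ has a composition factor with parameter $z(\kappa)w_V$. The module $M(\mu)\otimes V$ has a Verma filtration indexed by the weights of $V$.

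**Lemma 5.1.** *The sums $\sum_\mu[M(\mu):L(\kappa)]$ and the lengths of the Verma modules are bounded, uniformly in the highest weights.*

*Proof.* The statement does not depend on the base. Call $\kappa$ *typical* if no null root is active at it. Let $\kappa$ be typical and $[M(\mu):L(\kappa)]\ne0$. By (5.1) and (5.2), we have $z(\mu)\in Wz(\kappa)$, and $\mu-\kappa$ lies in the lattice of the real roots.

For real $\beta$, the integer $\langle\mu-\kappa,\beta^\vee\rangle$ therefore has at most $|W|$ possible values modulo $c_\beta$. Its absolute value is at most $\sum_\gamma c_\gamma|\langle\gamma,\beta^\vee\rangle|$. This is $O(c_\beta)$: for null $\gamma$ the order $c_\gamma$ is bounded, and for real $\gamma$ we have $q_\gamma^{\langle\beta,\gamma^\vee\rangle}=q_\beta^{\langle\gamma,\beta^\vee\rangle}$. So there are boundedly many $\mu$, and (5.1) bounds the multiplicities.

For general $\kappa$ we use [AYY], in the form [Ya, Theorem 4.1]. For a suitable base, $V$ is finite-dimensional if $w_V(\beta)=q_\beta^{m_\beta}$ with $m_\beta\gg0$ for all simple roots $\beta$ of the real root system. Choose the $m_\beta$ generically, and choose $w_V$ generically outside the span of the real roots. Then $w_V(\gamma)$ has infinite order for every null $\gamma$.

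So $z(\kappa)w_V^j$ is typical for some bounded $j\ge0$. Tensoring with $V^{\otimes j}$ bounds the sum for $\kappa$ by $(\dim V)^j$ times the sum for a typical weight.

Finally, by (5.1), the highest weights of the composition factors of $M(\mu)$ are now a bounded number of steps $\beta{\downarrow}$ away from $\mu$. This bounds the lengths. $\square$

For a sequence of parameters $z=z(\kappa)$, let $A(z)$ be the limit of the orders $e_\kappa\dot Ue_\kappa$.

**Lemma 5.2.** *Let $V$ be as above, with all weight spaces of dimension one. Let $V'$ be a composition factor of a tensor power of $V$. If $A(zw_{V'})$ is constant, then $A(z)$ is constant.*

*Proof.* The coproduct is $E_i\mapsto E_i\otimes1+K_i\otimes E_i$ and $F_i\mapsto F_i\otimes L_i+1\otimes F_i$. Let $\tilde\Lambda$ be the deformed character in degree $0$ of a module $M$, and let $\Lambda_V$ be the highest weight of $V$. Multiply the product of contravariant forms on $M_\mu\otimes V_\nu$ by the unit
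$$\Lambda_V(L_\mu)\,\tilde\Lambda(K_\nu)^{-1}\chi(\nu,\mu)^{-1}.$$
The resulting form is contravariant, as one checks on the two summands of the coproduct of $F_i$. Units of $S$ have square roots, so $(M\otimes V)_\kappa$ is isometric to $\bigoplus_\nu M_{\kappa-\nu}$, naturally in $M$.

Thus a $\tau$-fixed idempotent $\tilde e$ gives a $\tau$-fixed idempotent matrix $\tilde e'$ with $\tilde e'M=\tilde e(M\otimes V)$. It also gives a homomorphism $\tilde e\dot U\tilde e\to\tilde e'\dot U\tilde e'$ that commutes with $\tau$. Condition (a) of Lemma 4.4 holds by the Verma filtration of $M(\mu)\otimes V$.

Given a primitive $e$, enlarge it to $\tilde e$ by adding primitive idempotents for all composition factors of those $M(\mu)\otimes V$ on which $e$ is nonzero. The orders remain bounded by Lemma 5.1, and condition (b) holds.

By Lemmas 4.4 and 4.3 (3), constancy for a composition factor of $L\otimes V$ implies constancy for the simple module $L$. The lemma follows by iteration. $\square$

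### 5.2 Rank two

**Proposition 5.3.** *If $\theta=2$, then every $A(z)$ is constant.*

*Proof.* We are free to change the base. Call $z(\kappa)$ *small* if $a(\mu)\le2$ for all $\mu$ joined to $\kappa$ by steps $\beta{\downarrow}$. In that case $A(z)$ is constant by Lemmas 3.6 and 4.3 (2). This settles the case $N=2$, so we assume that $\chi$ is irreducible.

*No real roots.* The values of the $\chi_n$ have bounded order. If $z$ is not small, two independent roots are active at some weight, so the values of $z$ have bounded order too. Then the data do not depend on $n$. Hence $A(z)$ is defined over $\overline{\mathbb Q}[[t_i]]$, and it is constant.

If there is a real root, then by [H2] (see [Ya, Subsection 3.1]) $\chi$ is of type $\mathfrak{sl}(2|1)$, $B(1,1)$, the extra type of rank two, $A_2$, $B_2$ or $G_2$.

*Type $\mathfrak{sl}(2|1)$.* If both null roots are active, then $z_\beta=1$ for the real root $\beta$. So every $z$ is small.

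*Type $B(1,1)$ and the extra type.* There are two positive real roots, so typical parameters are small. By Lemma 5.2, it suffices to find a module $V$ with one-dimensional weight spaces such that $w_V$ has infinite order on both null roots. For $B(1,1)$, take the five-dimensional vector module.

For the extra type, we have $q_{11}=q$, $q_{12}^2=q^{-1}$, and $q_{22}=\omega$ has order $3$. The real roots are $\alpha_1$ and $\alpha_1+2\alpha_2$. Take $w_V(\alpha_1)=1$ and $w_V(\alpha_2)=-\omega q^{-1}$. This module is finite-dimensional by [Ya, Theorem 4.1]. It is typical, with $z_\beta=q_\beta$ for both real roots. Yamane's formula [Ya, Subsection 3.3] gives
$$\operatorname{ch}V=(1+e^{-\alpha_2}+e^{-2\alpha_2})(1+e^{-\alpha_1-\alpha_2}+e^{-2\alpha_1-2\alpha_2}),$$
which is multiplicity-free.

*Types $A_2$, $B_2$, $G_2$.* Write $q_\beta=q^{(\beta,\beta)/2}$, with $(\beta,\beta)=2$ for short roots. For an integral weight $\nu$, put $w_\nu(\alpha)=q^{(\nu,\alpha)}$. Let $V$ be the module of dimension $3$, $4$ or $7$. Every dominant weight $\eta$ is the highest weight of a composition factor of a tensor power of $V$. So Lemma 5.2 allows us to pass from $z$ to $zw_\eta^{-1}$.

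The coset $\{zw_\nu\}$ contains a small parameter $z_0$. To see this, note that the roots with $z_\beta\in q_\beta^{\mathbb Z}$ form a subsystem stable under its own reflections. If it contains all roots, take $z_0=1$. Otherwise it has at most three positive roots, and we can make one of them inactive by arranging $z_\beta=1$.

Call $z$ *regular* if $x(z)z^{-1}\ne w_{\nu-\nu'}$ for all $1\ne x\in W$ and all weights $\nu,\nu'$ of $V$. By (5.1) and (5.2), the module category splits according to the $W$-orbits of parameters.

Suppose that $z$ and $zw_\nu$ are regular, where $\nu$ is a weight of $V$. Tensoring with $V$ or $V^*$ and projecting gives adjoint exact functors between the two summands. By regularity they take Verma modules to Verma modules, and they are mutually inverse on highest weights. So they are inverse equivalences. Hence, for each $n$, the algebras $e_\kappa\dot Ue_\kappa$ for $z$ and for $zw_\nu$ are isomorphic.

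An irregular $z$ satisfies one of finitely many equations $z_\alpha=\mathrm{const}$, with $\alpha\ne0$. Choose a basis $\eta_1,\eta_2$ of the weight lattice consisting of dominant weights that are not orthogonal to any of these $\alpha$. Join $z_0$ to $z$ by fewer than $\operatorname{ord}q_n$ steps $w_{\eta_1}^{-1}$, followed by fewer than $\operatorname{ord}q_n$ steps $w_{\eta_2}^{-1}$.

Write each $\eta_j$ as a sum of weights of $V$. For $m\neq0$, an equation $q_n^{ml}=\mathrm{const}$ has at most $|m|$ solutions $l$ modulo $\operatorname{ord}q_n$. So all but boundedly many steps pass through regular parameters only, and these steps do not change the algebra. We cross the remaining steps by Lemma 5.2. Hence $A(z)$ is constant. $\square$

### 5.3 Arbitrary rank

**Proposition 5.4.** *Let $A$ be the limit of a bounded sequence of truncations of orders $e\dot Ue$. Then $A$ is constant.*

*Proof.* By Lemma 4.3 (4), it suffices to work at a prime $\mathfrak q=(t_\beta,t_\gamma)$. Take a real linear form on $\mathfrak A$ that vanishes on the plane spanned by $\beta,\gamma$ and on no root outside it. Add a small positive multiple of the height. The base of the resulting chamber has two simple roots in the plane, indexed by a set $J$. The positive roots in the plane are unchanged.

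Coinduction from $U_J$ is exact. So its left adjoint sends $\dot Ue$ to a projective $U_J$-module $Q$. Over $\mathbb F$, coinduction takes Verma modules to Verma modules. We label these as in Subsection 2.2, so that the maps $\beta'{\downarrow}$ for $U_J$ are those for $U$. By functoriality we get a homomorphism $\operatorname{End}(\dot Ue)\to\operatorname{End}Q$, which is an isomorphism over $\mathbb F$ and preserves the labels.

Truncate both sides at the same label. Only boundedly many indecomposable summands of $Q$ contribute. In the limit we get an inclusion $A\subset A^J$ of admissible orders with cell modules of the same ranks. The order $A^J$ is a truncation of an order that is constant by Lemma 5.1, Proposition 5.3 and Lemma 4.3 (3). So $A^J$ is constant.

Let $\mathfrak p\subset\mathfrak q$ have height one. If $\mathfrak p$ contains no $t_{\beta'}$, both orders are maximal at $\mathfrak p$. Otherwise $\mathfrak p=(t_{\beta'})$ with $\beta'$ in the plane. Then the completions are isomorphic by Lemma 4.2, so the discriminants agree. In both cases $A_{\mathfrak p}=A^J_{\mathfrak p}$. Since both orders are free, $A_{\mathfrak q}=A^J_{\mathfrak q}$. $\square$

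### 5.4 Reduction modulo $p$

We consider two situations, with $\mathbb K=\overline{\mathbb Q}_p$ and $\Lambda(L_\alpha)=1$.

(I) The data $\chi,\Lambda$ are the Teichmüller lifts of data satisfying (1.1) over a finite field. The ring $O$ is the ring of Witt vectors of this field, and $\varpi=1$. Lifting preserves multiplicative relations, so it preserves $R_+$, $H$ and $\Psi$.

(II) The data are those of (1.2), with $O=\mathbb Z_p[\zeta]$ and $\varpi=\zeta-1$.

Put $s_\alpha=(\exp(\varpi t_\alpha)-1)/\varpi$ and $S_O=O[[s_{\alpha_i}\,|\,i\in I]]\subset S$. The elements $1_\mu$, $F_i$ and $\varpi^{-1}E_i$ generate a $\tau$-stable $S_O$-form of $\dot U$ with a triangular decomposition, because $\varpi^{-1}(L_i-K_i)1_\mu\in S_O1_\mu$.

Let $\bar L(\mu)$ be the simple modules of this form. In (I), $\bar L(0)$ is the irreducible module for the given data over the finite field, since it has the same word matrices. In (II), it is $\widehat L(\lambda)$ by Lemma 6.1 below.

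By [HY, Theorem 7.3], the Gram determinant of a weight space of $M(\mu)$ is a nonzero constant times a product of factors
$$z_\beta(\mu)\exp(\varpi t_\beta)-q_\beta^m\qquad(0<m<c_\beta).$$
In both situations, such a factor is, up to a constant and a unit of $S_O$, either $1$ or $s_\beta$.

The determinant is nonzero modulo the maximal ideal of $O$. In (I) this follows from the non-degeneracy of the pairing of the Nichols algebras over the finite field, which have the same character $H$. In (II) it follows from Lemma 6.1. So the determinant is a unit times a product of the $s_\beta$. By Lemma 2.1, $\prod_\beta s_\beta$ times the inverse Gram matrix has entries in $S_O$.

**Theorem 5.5.** *We have $\operatorname{ch}\bar L(\mu)=\operatorname{ch}L(\mu)$ for all $\mu$, provided that $p$ is large in terms of $\theta$ in situation (I), and in terms of $\mathfrak g$ in situation (II).*

*Proof.* Suppose that there is a sequence of counterexamples with $p\to\infty$. In each of them, some $\bar L(\kappa)$ occurs in the reduction of an $L(\mu)$ with $\mu\ne\kappa$. Fix $\kappa$ and take the least such $\mu$. Let $e$ be a $\tau$-fixed primitive idempotent for $\bar L(\kappa)$ in the $S_O$-form.

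The rank of $G_\mu|_{t=0}$ is $\dim eL(\mu)$, which is positive. Its rank modulo the maximal ideal is $\dim e\bar L(\mu)=0$.

By minimality, for $\mu'<\mu$ we have $\operatorname{rank}eM(\mu')=[M(\mu'):L(\kappa)]$. The sum of these ranks is bounded by Lemma 5.1. The proof of (5.1) works over $S_O$, and it bounds $\operatorname{rank}eM(\mu)$. So the truncations at $\mu$ form a bounded sequence.

Let $\mathcal O\subset k$ be the ultraproduct of the rings $\overline{\mathbb Z}_p$. It is a valuation ring containing $\mathbb Q$. An element of $S_O$, expanded in the $t_i$, has integral coefficients in degrees less than $p$. So a sequence of such elements has its limit in $\mathcal O[[t_i]]$. The limit of $s_\beta/t_\beta$ is a unit of this ring.

The limit of our truncations is therefore an admissible order over $\mathcal O[[t_i]]$. It is constant over $k[[t_i]]$ by Proposition 5.4. Its matrix $G_\mu|_{t=0}$ is nonzero and has entries in the maximal ideal of $\mathcal O$. This contradicts Proposition 4.5. $\square$

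Theorems 3.5 and 5.5 prove Theorem 1.2 (1), and they prove Theorem 1.1 for finite fields.

### 5.5 General case

*Proof of Theorem 1.1.* Let $p_0$ be the bound for finite fields, and let $\mathbb K$ have characteristic $0$ or at least $p_0$. We fix $d$ and work modulo degrees $-\nu$ with $\nu$ of height greater than $d$.

Consider the subring of $\mathbb K$ generated by the $q_{ij}^{\pm1}$ and the $\Lambda(K_iL_i^{-1})^{\pm1}$. Invert the following elements:

* the primes less than $p_0$;
* a nonzero minor of maximal size of each word matrix in our range;
* the elements $m-1$, for finitely many Laurent monomials $m\ne1$ in the parameters.

The resulting finitely generated ring maps onto a finite field of characteristic at least $p_0$. This specialization preserves $\operatorname{ch}L(\Lambda)$ in our range, and it preserves all multiplicative relations.

We choose the monomials so that it also preserves $R_+$, condition (1.1), the finite orders $c_\beta$, and the series $H$ in our range. We further require that, for $\mu$ in our range, it create no new equality $z_\beta(\mu)=q_\beta^n$ with $0\le n\le d$ or with $c_\beta<\infty$.

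Then $T_\beta$ and the contribution of $\beta$ to $a(\mu)$ are unchanged in our range, with one possible exception. This is the case where $c_\beta=\infty$ and $z_\beta(0)$ becomes a power of $q_\beta$ only after specialization. For such $\beta$, the formula for $N_{ij}$ in a base containing $\beta$ shows that $\chi(\beta,\mu)^2\in q_\beta^{\mathbb Z}$ for all $\mu$. So $\beta$ was active nowhere, and it becomes active throughout our range, with $\beta{\downarrow}\mu$ outside the range. Thus $T_\beta$ changes from $1$ to $v$, and every $a(\mu)$ increases by $1$.

In all cases $\Psi$ is unchanged in our range. The theorem for finite fields therefore gives the assertion up to height $d$. By uniqueness, the solutions for different $d$ are compatible. $\square$

## 6 Appendix: Supergroups

Keep the notation of Theorem 1.2, with $p$ large. For the bicharacter (1.2), the integers $N_{ij}$ of all bases agree with those for a generic parameter. So $R_+$ consists of the positive roots of $\mathfrak g$ that are not twice a root [Ya, Remark 3.1].

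The order $c_\beta$ is $p$ for even $\beta$, $2$ for odd isotropic $\beta$, and $2p$ for odd non-isotropic $\beta$. Hence
$$H=\prod_{\alpha>0\ \mathrm{even}}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}\prod_{\gamma>0\ \mathrm{odd}}(1+e^{-\gamma}),$$
where the products run over the roots of $\mathfrak g$. This is the character of a baby Verma module.

**Lemma 6.1.** *In situation (II), we have $\operatorname{ch}\bar L(0)=e^{-\lambda}\operatorname{ch}\widehat L(\lambda)$, and the Gram determinants of $M(\mu)$ are nonzero modulo $\varpi$.*

*Proof.* Let $\sigma_i$ act in degree $\mu$ by $(-1)^{|\alpha_i||\mu|}$, and put $\tilde e_i=-\sigma_iE_i/2\varpi$. Modulo $\varpi$, in degree $\mu$, we have
$$\tilde e_iF_j-(-1)^{|\alpha_i||\alpha_j|}F_j\tilde e_i=\delta_{ij}\big((\lambda+\mu,\alpha_i)+\tfrac12s_{\alpha_i}\big).$$
These are the relations of the Chevalley generators of $\operatorname{Lie}(G)$. So the word matrices reduce, up to units in rows and columns, to those of $\operatorname{Lie}(G)$. Setting $s=0$ gives the first assertion.

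For the second, it suffices to show that the baby Verma module with an indeterminate highest weight is simple, since its character is $H$. We use Shapovalov's argument. Take the PBW monomials with exponents $m_\alpha<p$ for even roots and $m_\alpha\le1$ for odd roots. The pairing of monomials with $l$ and $l'$ factors has degree at most $\min(l,l')$ in the highest weight. For $l=l'$, its part of degree $l$ is diagonal, with entries $\pm\prod_\alpha m_\alpha!\,h_\alpha^{m_\alpha}$, where $h_\alpha=[e_\alpha,f_\alpha]\ne0$. So the determinant has a nonzero leading term. $\square$

*Proof of Theorem 1.2 (2).* This is the usual Clifford theory; compare [Ku], [SW], [Sh]. A $G$-module is a $G_0$-module with a compatible action of $\operatorname{Lie}(G)$. Let $\mathfrak u$ be the restricted enveloping algebra, and let $Z$ be a simple $\mathfrak u$-module.

The connected group $G_0$ preserves the annihilator of $Z$, so it acts on $\operatorname{End}Z$. This projective representation lifts to a representation, because the derived group of $G_0$ is simply connected. Its differential differs from the given action by a restricted character of $\operatorname{Lie}(G_0)$. We remove this difference by twisting with a character of $G_0$. Thus $Z$ extends to a $G$-module, with character $\operatorname{ch}\widehat L(\lambda)$ for some $\lambda$.

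The other gradings of $Z$ have the characters $e^{p\nu}\operatorname{ch}\widehat L(\lambda)$. Such a character is Weyl invariant exactly when $\nu$ is a character of $G_0$. So $\widehat L(\lambda')$ extends to $G$ if and only if its character is Weyl invariant.

Let $L$ be an irreducible $G$-module. An isotypic component of its $\mathfrak u$-socle is $G_0$-stable, so it equals $L$. Hence $L\cong Z\otimes\operatorname{Hom}_{\mathfrak u}(Z,L)$ for some $Z$. The second factor is an irreducible $G_0$-module on which the Lie algebra acts trivially, so it is a Frobenius twist. Conversely, every such tensor product is irreducible. $\square$
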